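# The price of permutation: universal optimality of permutation tests, with sharp constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Permutation tests have been proved minimax optimal one model at a time. We compare them with all valid tests, on arbitrary sample spaces and against arbitrary alternatives. If any test of independence has level α and type II error β ≥ α with n observations, then a permutation test has the same guarantees with Cn observations, where C is absolute. For consistent testing we find the exact price. It is a factor 2 for independence and D for mutual independence of D variables. For comparing K distributions it is 1+o(1) when n ≫ log K, and an explicit diverging factor when n ≪ log K. For conditional independence, permutation tests can be polynomially suboptimal.

## 1. Introduction

### 1.1 What was known

Lehmann and Stein [19] showed that tests with rejection probability exactly α throughout a nonparametric null are permutation tests. Minimax theory concerns the larger class of tests with rejection probability at most α. Hoeffding [14] compared permutation tests with other tests asymptotically, for statistics whose permutation distribution has a limit.

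Minimax results are recent. Kim [16] proved that a permuted maximum of pairwise maximum mean discrepancies (MMDs) is rate optimal for comparing many distributions, for bounded kernels and sparse alternatives. He left open unbounded kernels, other metrics, and simultaneous power against dense alternatives. Optimality has since been proved for multinomial, Hölder and Sobolev-type classes [1, 3, 9, 17, 21] and for some conditional independence problems [18]. Each result concerns particular statistics and alternatives. Sharp dependence on α is usually sought through concentration inequalities under permutation, which are still being developed for quadratic statistics [22].

The general question behind this work is: *how much can be lost by insisting on a permutation test?* Naive sample splitting bounds the loss by a factor that grows as α → 0. We know of no earlier general bound that is uniform in α, and of no sharp constant. This paper gives both.

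### 1.2 Definitions

Let a finite group G act on data sets. Following [19], a **level-α permutation test** is a measurable function ψ with values in [0,1] such that

$$\frac1{|G|}\sum_{g\in G}\psi(gz)\le\alpha\quad\text{for every data set }z.\tag{1}$$

The usual p-value test of any statistic satisfies (1). Conversely, the usual level-2α test with statistic ψ rejects whenever ψ ≥ 1/2. So the two notions agree up to a factor 2 in the error probabilities. A permutation test remains one if further observations are supplied and ignored.

We study two problems.

* **Independence.** We observe N i.i.d. rows from a law P on a product of D ≥ 2 spaces. The null consists of all product laws, and G = S_N^D permutes the columns separately. We write $P_\times$ for the product of the marginals of P. Our tests are symmetric in the rows, so one column may be kept fixed.
* **K samples.** We observe independent samples from $P_1,\dots,P_K$. The null is $P_1=\dots=P_K$, and G permutes the pooled sample.

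A sequence of tests is **consistent** against classes $\mathcal A$ of alternatives if its worst type I and type II errors tend to zero.

### 1.3 Results

**Theorem 1 (universal optimality).** There is an absolute constant C with the following property. Let 0 < α ≤ β ≤ 1/4 and let $\mathcal A$ be any class of alternatives. Suppose some test has level α and power at least 1−β on $\mathcal A$. Then so does a permutation test that uses

* Cn pairs, if the given test is a test of independence (D = 2) using n pairs;
* $C(n_k+\log(K/\beta))$ observations from group k, if the given test is a K-sample test using $n_k$.

The next four theorems give the sharp constants. The tests constructed there depend on a statistic T, but not on the threshold c or on the alternative. Hence the null distribution of T need not be known, and any adaptivity of T is inherited.

**Theorem 2 (independence).** Let T be any real statistic of n rows and let α ∈ (0,1).

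(a) If Dn ≥ 1+16/α², there is a level-α permutation test on Dn rows whose type II error, for all P and c, is at most

$$P^n(T\le c)+\frac4\alpha\,P_\times^n(T>c).$$

(b) Let D = 2. For all n and α there is a level-α permutation test on 2n rows whose type II error, for all P and c, is at most

$$P^n(T\le c)+\Big(\frac4\alpha\Big)^{C_0}\sup_{Q\text{ product}}Q^n(T>c).$$

Here $C_0$ is absolute. One can take $C_0=5$ once n/log(4/α) exceeds an absolute constant.

**Theorem 3 (the factor D is necessary).** Fix D ≥ 2 and ε, δ ∈ (0,1). For all large n there are a finite set V and a class $\mathcal A$ of laws on $V^D$ such that:

* some test on n rows has level δ over all product laws and power at least 1−δ on $\mathcal A$;
* for every α, every level-α permutation test on at most (D−ε)n rows has power at most α+δ at some member of $\mathcal A$.

For K samples of sizes $n_k$, put $n_+=\sum_k n_k$, $\mathbf P=\bigotimes_kP_k^{n_k}$ and $\bar P=\sum_k(n_k/n_+)P_k$.

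**Theorem 4 (K samples).** Let T be any statistic of samples of sizes $n_k$, and let 0 < η ≤ 1. For any sizes $m_k\ge(1+2\eta)n_k$ there is a level-α permutation test whose type II error, for all $(P_k)$ and c, is at most

$$\mathbf P(T\le c)+\frac1\alpha\bar P^{\,n_+}(T>c)+2\sum_ke^{-\eta^2n_k/5}.$$

**Theorem 5 (many small samples).** Let K → ∞ and $n_k=n=o(\log K)$. Fix α, ε ∈ (0,1) and put

$$m^*=\frac{\log K}{\log\big((\log K)/n\big)}.$$

(a) For any T there is a level-α permutation test with ⌈(1+ε)m*⌉ observations per group and type II error at most $\mathbf P(T\le c)+\alpha^{-1}\bar P^{\,nK}(T>c)+o(1)$, uniformly in T, c and $(P_k)$.

(b) There are classes $\mathcal A$ that admit consistent tests with n observations per group, while every level-α permutation test with at most (1−ε)m* observations per group has power at most α+o(1) at some member of $\mathcal A$.

The conclusion of Theorem 1 is not a formal consequence of group invariance, and its condition α ≤ β cannot be dropped.

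**Proposition 6.** (a) There is a conditional independence problem with M strata that admits consistent tests when n/√M → ∞, while every level-α within-stratum permutation test with $o(M^{2/3})$ observations has minimum power at most α+o(1).

(b) For arbitrarily large n there is an independence problem in which level 1/4 and type II error $2e^{-n/8}$ are attainable with n pairs, while permutation tests need $\Omega(n^{3/2})$ pairs.

Letting α → 0 slowly gives the following summary.

| Problem with a consistent test of sample size n | Sample size for a consistent permutation test |
|---|---|
| K samples, n ≫ log K | (1+o(1))n suffices |
| K samples, n ≪ log K | (1+o(1))m* suffices, and is sharp |
| Independence of D variables | Dn suffices, and the factor D is sharp |
| Conditional independence | $n^{4/3-o(1)}$ can be necessary |

Our tests evaluate T on subsamples. Under moderate dependence no modification is needed. This complement follows quickly from known χ² bounds [2, 12, 15].

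**Proposition 7.** For independence with D = 2, let $\rho=\chi^2(P\|P_\times)$ and $\mathbf Q=P_\times^n$. For K samples, let $\rho=\sum_k(n_k/n_+)\chi^2(P_k\|\bar P)$ and $\mathbf Q=\bar P^{\,n_+}$. If ρ < 1, the ordinary permutation test of any T, with no extra observations, has type II error at most

$$\Pr(T\le c)+\alpha^{-1}\sqrt{\mathbf Q(T>c)/(1-\rho)}.$$

**Consequences.** The existence of a rate-optimal permutation test reduces to a calculation with independent data. For example, the optimal high-confidence sample complexity of discrete independence testing [8] is attained by permutation tests, in all parameters. For n ≫ log K, Kim's three open questions reduce to questions without permutations.

For unbounded kernels the reduction gives the answer at once. Suppose only that $E_{P_k}h(X,X)\le\sigma^2$ for the kernel h. Let T be the largest distance between the geometric median-of-means estimates [20] of the kernel mean embeddings. If $n\gtrsim\log(K/\alpha\beta)$, a union bound and Theorem 4 give an exact test that detects a maximal MMD of order $\sigma\sqrt{\log(K/\alpha\beta)/n}$.

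**Scope.** The theorems compare sample sizes. They do not assert equal power at a fixed level or address computation. The constant in Theorem 1 is large, and the examples in Theorems 3 and 5(b) use very large alphabets.

## 2. A two-part permutation test

Under an alternative, the permutation distribution of T can be far from its null distribution, because the permuted columns still come from the same rows. We show that this discrepancy is itself exact permutation evidence against the null.

### 2.1 A mixing lemma

Let Ω be the family of n-subsets of [N], with N ≥ 2n, under the uniform measure. For 0 ≤ t ≤ n, let $\mathsf M_tf(A)$ be the average of f(B) over the sets B with |A∩B| = t. Let O be the size of the intersection of two independent uniform members of Ω. We use these standard facts about the Johnson scheme [6, 7, 10].

* $L^2(\Omega)$ is the orthogonal sum of spaces $W_0,\dots,W_n$, where $W_0$ consists of the constants. Their dimensions are $d_k=\binom Nk-\binom N{k-1}$. If N ≥ 5, then $d_k\ge N-1$ for k ≥ 1.
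* $W_k$ contains $v(B)=\prod_{i\le k}(1_B(a_i)-1_B(b_i))$ for any 2k distinct points $a_i,b_i$.
* $\mathsf M_t$ acts on $W_k$ as a scalar $\omega_k(t)\in[-1,1]$, which is a polynomial of degree k in t.
* The function $B\mapsto\omega_k(|A\cap B|)$ lies in $W_k$, and

$$E\,\omega_k(O)\omega_l(O)=1\{k=l\}/d_k.\tag{2}$$

For a signed measure ν on $\Omega^D$ of total mass one and $k\in\{0,\dots,n\}^D$, define

$$\lambda_k(\nu)=\sum_{I,I'}\nu(I)\nu(I')\prod_{j=1}^D\omega_{k_j}(|I_j\cap I'_j|).$$

**Lemma 8.** Suppose $\lambda_k(\nu)\le\lambda$ for all k ≠ 0, where λ ≥ 0. Let $f:\Omega^D\to[0,1]$ have mean $\bar f$, and let g be uniform on $S_N^D$. Then $H=\sum_I\nu(I)f(gI)$ has mean $\bar f$ and variance at most $\lambda\bar f$.

*Proof.* Each gI is uniform, which gives the mean. Let $f_k$ be the component of f in $\bigotimes_jW_{k_j}$. With $t_j=|I_j\cap I_j'|$,

$$Ef(gI)f(gI')=\Big\langle f,\Big(\bigotimes_j\mathsf M_{t_j}\Big)f\Big\rangle=\sum_k\|f_k\|^2\prod_j\omega_{k_j}(t_j).$$

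Hence $\operatorname{Var}H=\sum_{k\ne0}\lambda_k(\nu)\|f_k\|^2\le\lambda Ef^2\le\lambda\bar f$. ∎

Below, $\lambda_k$ is small because the dimensions $d_k$ are large. This is the mechanism behind mixing in quasirandom groups [11].

### 2.2 The test

Let z have N rows and let $I\in\Omega^D$. Form a data set $z_I$ with n rows as follows. Its column j lists the entries $z_{ij}$, $i\in I_j$, in uniformly random order, independently for each j.

Let q = q(z) be the smallest number with $\Pr(T(z_I)>q)\le\alpha/2$ for uniform I. Put

$$f_z(I)=\Pr\big(T(z_I)\ge q\mid I\big).$$

Then q is G-invariant, and the mean of $f_z$ satisfies $\bar f_z\ge\alpha/2$.

**Reject** if at least one of the following holds.

1. The value of T on n intact rows, drawn at random without replacement, exceeds q.
2. $\sum_I\nu(I)f_z(I)\le\alpha/4$.

**Lemma 9.** If $\lambda_k(\nu)\le\alpha^2/16$ for all k ≠ 0, this is a level-α permutation test. For $Z\sim P^N$ and any c, its type II error is at most

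$$P^n(T\le c)+\frac4\alpha\sum_I|\nu(I)|\Pr\big(T(Z_I)>c\big).\tag{3}$$

*Proof.* Replace z by gz with g uniform, where $(gz)_{ij}=z_{g_j(i),j}$. The rows in condition 1 are then distributed as $z_I$ with I uniform. So condition 1 has probability at most α/2.

Also $f_{gz}(I)=f_z(gI)$ and $\alpha/4\le\bar f_z/2$. By Lemma 8 and Chebyshev's inequality, condition 2 has probability at most $4(\alpha^2/16)/\bar f_z\le\alpha/2$. This proves (1).

Now suppose the test accepts although the value of T in condition 1 exceeds c. Then q > c, so

$$\frac\alpha4<\sum_I\nu(I)f_Z(I)\le\sum_I|\nu(I)|\Pr\big(T(Z_I)>c\mid Z\big).$$

Markov's inequality gives (3). ∎

## 3. Proof of Theorem 2

### 3.1 Part (a)

Take N = Dn and let ν be uniform on the ordered partitions of [N] into D sets of size n. For each such I we have $Z_I\sim P_\times^n$.

Under ν⊗ν, each $|I_j\cap I'_j|$ is distributed as O. If exactly one $k_j$ is nonzero, then $\lambda_k(\nu)=0$ by (2). If at least two are nonzero, apply Cauchy–Schwarz and (2) to two such factors and bound the others by 1. This gives $\lambda_k(\nu)\le1/(N-1)\le\alpha^2/16$. Lemma 9 finishes the proof. ∎

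### 3.2 Part (b)

For small α, disjoint halves do not mix well enough. We use a signed measure that extrapolates from small overlaps to the typical overlap.

Let N = 2n, and let $\nu_t$ be uniform on the pairs (A,B) with |A∩B| = t. Let $\nu=\sum_tu_t\nu_t$ with $\sum_t u_t=1$.

Take independent $(A,B)\sim\nu_t$ and $(A',B')\sim\nu_{t'}$. Averaging $\omega_l(|B\cap B'|)$ over B and then over B′ gives $\omega_l(t)\omega_l(t')\omega_l(|A\cap A'|)$. So by (2),

$$\lambda_{(k,l)}(\nu)=1\{k=l\}\,\frac1{d_k}\Big(\sum_tu_t\omega_k(t)\Big)^2.\tag{4}$$

Let Δ be the forward difference, and put

$$\mu_j=E\binom Oj=\binom nj^2\Big/\binom{2n}j\le\frac{(n/2)^j}{j!}.$$

For 1 ≤ r ≤ n, define the weights $u_t$ by requiring, for all functions h,

$$\sum_tu_th(t)=\sum_{j<r}\mu_j\Delta^jh(0).\tag{5}$$

Taking h = 1 shows that they sum to one.

**Step 1: $|\Delta^r\omega_k(s)|\le(4k/n)^r$ for 0 ≤ s ≤ n−r.**

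Fix A and take $v\in W_k$ as in Section 2.1, with all $a_i\in A$ and all $b_i\notin A$. Then v(A) = 1, so $\omega_k(t)=\mathsf M_tv(A)$.

Choose B uniformly with |A∩B| = s. Sample $x_1,\dots,x_r$ from A∖B and $y_1,\dots,y_r$ from B∖A, without replacement. For J ⊂ [r], obtain $B_J$ from B by replacing $y_j$ with $x_j$ for each j ∈ J. By symmetry, $B_J$ is uniform among the sets meeting A in s+|J| points. Therefore

$$\Delta^r\omega_k(s)=E\sum_{J\subset[r]}(-1)^{r-|J|}v(B_J).$$

The sum has modulus at most $2^r$. It vanishes unless, for every j, either $x_j\in\{a_i\}$ or $y_j\in\{b_i\}$. By symmetry again, $(x_j)$ and $(y_j)$ are independent samples without replacement from A and its complement. A union bound shows that this event has probability at most $2^r(k/n)^r$.

**Step 2: $\lambda_{(k,l)}(\nu)\le(\kappa r/n)^r$ for (k,l) ≠ 0, where κ = 1250.**

Newton's interpolation formula gives, for 0 ≤ t ≤ n,

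$$\Big|h(t)-\sum_{j<r}\binom tj\Delta^jh(0)\Big|\le\binom tr\max_{0\le s\le n-r}|\Delta^rh(s)|.$$

Take $h=\omega_k$ with k ≥ 1, and average over t = O. Since $E\omega_k(O)=0$, Step 1 yields

$$\Big|\sum_tu_t\omega_k(t)\Big|\le\mu_r(4k/n)^r\le(2ek/r)^r.$$

If k < r, the left side is zero because $\Delta^r\omega_k=0$.

For r ≤ k ≤ n, put x = k/r. Then $k+1\le2rx\le(2x)^r$, and

$$d_k=\binom{2n}k\frac{2n-2k+1}{2n-k+1}\ge\frac{(2n/k)^k}{k+1}\ge\frac{2^k(n/k)^r}{(2x)^r}.$$

So (4) is at most $(8e^2x^42^{-x}\,r/n)^r$. Since $x^42^{-x}\le21$, the claim follows.

**Step 3: if $|I_1\cap I_2|=t$, then $\Pr(T(Z_I)>c)\le e^{2t}\gamma$, where $\gamma=\sup_{Q\text{ product}}Q^n(T>c)$.**

Condition on the t shared rows. The two columns of $Z_I$ are then independent. The first is a random ordering of t fixed points $\xi_1,\dots,\xi_t$ and n−t independent draws from the first marginal $P_X$.

This is also the law of an i.i.d. n-sample from the mixture

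$$(1-t/n)P_X+\frac1n\sum_{i\le t}\delta_{\xi_i},$$

conditioned on each of the t point-mass components being selected exactly once. That event has probability

$$\frac{n!\,(n-t)^{n-t}}{(n-t)!\,n^n}=\prod_{j=n-t+1}^n(1-1/j)^{j-1}\ge e^{-t},$$

with $0^0=1$. The same holds for the second column. So the conditional law of $Z_I$ is at most $e^{2t}Q^n$ for some product law Q, which proves the claim.

By Step 3 and (5), the sum in (3) is at most

$$\gamma\sum_{j<r}\mu_j(1+e^2)^j\le\gamma\sum_{j<r}\frac{(4.2n)^j}{j!}\le\gamma\Big(\frac{12n}{r-1}\Big)^{r-1}.\tag{6}$$

The last factor is read as 1 when r = 1. We used $\sum_{j\le s}y^j/j!\le(ey/s)^s$ for 1 ≤ s ≤ y.

**Step 4: choice of r.**

First suppose $n>12\kappa^2\log(4/\alpha)$. Put $R=\lfloor n/(12\kappa^2)\rfloor+1$. Then $\log(4/\alpha)<R\le n/(6\kappa^2)$, so

$$(\kappa R/n)^R\le(6\kappa)^{-R}\le\alpha^2/16.$$

Let r ≤ R be the least positive integer with $(\kappa r/n)^r\le\alpha^2/16$. By Step 2, Lemma 9 applies. If s = r−1 is positive, then $s\le n/(12\kappa^2)$, and minimality of r gives

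$$(12n/s)^s\le\big(n/(\kappa s)\big)^{2s}\le(4/\alpha)^4.$$

Now (3) and (6) prove the claim with $C_0=5$.

If instead $n\le12\kappa^2\log(4/\alpha)$, let ν be uniform on Ω². Then $\lambda_k(\nu)=0$ for k ≠ 0. By Step 3, the sum in (3) is at most $e^{2n}\gamma\le(4/\alpha)^{24\kappa^2}\gamma$. ∎

## 4. Proof of Theorem 3

We plant a structure in a sparse random hypergraph. It will be recognizable from n rows and impossible for a product law to imitate. On fewer than (D−ε)n rows it will look fully symmetric.

Put N = ⌊(D−ε)n⌋ ≥ n, t = Dn−N ≥ εn and s = ⌈D²n²/δ⌉. It suffices to consider permutation tests on exactly N rows.

A *configuration* is a D-tuple of n-subsets of V. Let u be an s×D array over V with distinct entries within each column. For a tuple I of n-subsets of [s], let u[I] be the configuration $(\{u_{ij}:i\in I_j\})_{j\le D}$. Define

$$\mathcal E(u)=\{u[I]:|I_1\cup\dots\cup I_D|\le N\},\qquad L=|\mathcal E(u)|.$$

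The number L does not depend on u or V. To bound it, draw the Dn elements of a uniform I one at a time. Each repeats an earlier index with conditional probability at most Dn/s, and at least t repeats are needed. Hence

$$L\Big/\binom sn^D\le\binom{Dn}t\Big(\frac{Dn}s\Big)^t\le\frac1{t!}.\tag{7}$$

Let $\mathcal E_0$ contain each configuration independently with probability $\theta=|V|^{-1/(2L)}$. Choose u uniformly and independently, and set $\mathcal E=\mathcal E_0\cup\mathcal E(u)$. We keep n fixed and let |V| → ∞.

**Sparsity.** Call $\mathcal E$ *sparse* if, for all sets $V_1,\dots,V_D\subset V$ of size at most s, it has at most 4DsL members whose j-th set lies in $V_j$ for every j. A union bound applied to $\mathcal E_0$ shows that this fails with probability at most

$$|V|^{Ds}\,2^{\binom sn^D}\theta^{3DsL}\longrightarrow0.$$

**Symmetry.** Let u° consist of the first N rows of u. Let $\mathcal E^\circ$ be the set of all configurations whose j-th set lies in column j of u°, for every j. Then $\mathcal E^\circ\subset\mathcal E(u)$. The law of $(\mathcal E_0\cup\mathcal E^\circ,u^\circ)$ is invariant under $u^\circ\mapsto gu^\circ$ for every g ∈ G.

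Given u°, the likelihood ratio of $\mathcal E$ with respect to $\mathcal E_0\cup\mathcal E^\circ$ is the average, over completions u, of

$$1\{\mathcal E(u)\subset\mathcal E\}\,\theta^{-|\mathcal E(u)\setminus\mathcal E^\circ|}.$$

Its second moment is $E\,\theta^{-|(\mathcal E(u)\cap\mathcal E(u'))\setminus\mathcal E^\circ|}$, where u and u′ are independent completions. The exponent is zero unless u and u′ share a new entry in some column. So the second moment is at most

$$1+|V|^{1/2}\frac{Ds^2}{|V|-N}\longrightarrow1.$$

For uniform g, the total variation distance between $(\mathcal E,u^\circ)$ and $(\mathcal E,gu^\circ)$ therefore tends to zero.

We may thus fix V and a sparse realization of $\mathcal E$ for which the conditional laws of u° and gu° are within δ/2 in total variation. Let $P_u$ be uniform on the rows of u, and set

$$\mathcal A=\{P_u:\mathcal E(u)\subset\mathcal E\}.$$

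**Permutation tests fail.** Draw u from its conditional law given $\mathcal E$. Then $P_u\in\mathcal A$, and the rows of u are exchangeable. An N-sample from $P_u$ repeats a row with probability at most N²/(2s) ≤ δ/2. Given that it does not, it is distributed as u°. So a level-α permutation test ψ has average power at most $E\psi(gu^\circ)+\delta\le\alpha+\delta$.

**A valid test succeeds.** Given n rows, reject if no column has ties and the D sets of column values form a member of $\mathcal E$. The power on $\mathcal A$ is at least 1−n²/(2s) ≥ 1−δ.

It remains to bound the level. Let $p_1\otimes\dots\otimes p_D$ be any product law, and extend the sample X to s rows. Put

$$w(I)=\prod_j\prod_{i\in I_j}\#\{i'\le s:X_{i'j}=X_{ij}\}.$$

If X[I] is a configuration, it arises from exactly w(I) index tuples. Sparsity therefore gives

$$\sum_I\frac{1\{X[I]\in\mathcal E\}}{w(I)}\le4DsL.$$

Under a product law all terms have the same expectation. Writing w = w([n],…,[n]) and using (7),

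$$E\big[1\{\text{reject}\}/w\big]\le4Ds/t!.\tag{8}$$

Let $M_j=\sum_{i\le n}p_j(X_{ij})$. Condition on the first n rows, assumed free of ties in every column. The mixed moments of multinomial counts give

$$E[w\mid\text{first }n\text{ rows}]\le\prod_{j}\prod_{i\le n}\big(1+s\,p_j(X_{ij})\big)\le e^{s\sum_jM_j}.$$

By Jensen's inequality, the conditional mean of 1/w is at least $e^{-s\sum_jM_j}$.

Next split the first n rows into two parts, each of size at least n/3. Suppose column j has no ties and $M_j>b/n$. Then the values in one part have $p_j$-mass above b/(2n), and the other part avoids them. This has probability at most $2e^{-b/6}$. Combining this with (8),

$$\Pr(\text{reject})\le2De^{-b/6}+4Ds\,e^{Dbs/n}/t!.$$

Choose b = b(D,δ) so that the first term is δ/2. The second is at most $e^{O(n)}/\lceil\varepsilon n\rceil!$, which tends to zero uniformly in V and in the product law. ∎

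## 5. The K-sample problem

### 5.1 Proof of Theorem 4

The argument combines a multinomial coupling, as in [5], with the conditional randomization test [4].

Draw $M\sim\mathrm{Poisson}((1+\eta)n_+)$ and i.i.d. labels $\ell_1,\dots,\ell_M$ with $\Pr(\ell_i=k)=n_k/n_+$. Let $N_k$ be the number of labels equal to k. If some $N_k>m_k$, accept. Otherwise let $Y_i$ be the next unused observation of group $\ell_i$.

For a label vector ℓ′, let S(ℓ′,Y) be the value of T on the first $n_k$ observations labelled k, for k ≤ K. Put S = −∞ if some label occurs too rarely. Reject if

$$p(\ell,Y):=\Pr{}_{\ell'}\big(S(\ell',Y)\ge S(\ell,Y)\big)\le\alpha,$$

where ℓ′ is a fresh i.i.d. label vector of length M.

*Level.* Permute the pooled data uniformly. Given M and any ℓ with all $N_k\le m_k$, the vector Y is a uniform ordered sample from the pool. Its law does not depend on ℓ. So, given M, the rejection probability is at most Pr(p(ℓ,Y) ≤ α) computed with ℓ and Y independent. This is at most α.

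*Power.* By Poisson tail bounds, $n_k\le N_k\le m_k$ for all k except with probability $2\sum_ke^{-\eta^2n_k/5}$. On this event S(ℓ,Y) is the value of T on the first $n_k$ observations of each group.

Extend each group to an infinite i.i.d. sequence, so that Y is always defined. Given M, the $Y_i$ are then i.i.d. with law $\bar P$. Hence

$$\Pr(S(\ell',Y)>c)\le\bar P^{\,n_+}(T>c).$$

If S(ℓ,Y) > c and p(ℓ,Y) > α, then $\Pr_{\ell'}(S(\ell',Y)>c)>\alpha$. Markov's inequality finishes the proof. ∎

### 5.2 Proof of Theorem 5

We use that m*/n → ∞ and $m^*\log(m^*/n)\sim\log K$.

**(a)** Let m = ⌈(1+ε)m*⌉ and J = ⌈1/α⌉−1. Evaluate T on the first n observations of each group. Then build J reference data sets of the same shape. Fill each of their entries with the next unused observation from an independently and uniformly chosen group. Accept if a group runs out. Otherwise reject if the first value of T strictly exceeds all J reference values.

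Under a uniform permutation of the pool, the J+1 disjoint data sets are exchangeable. So the level is at most 1/(J+1) ≤ α.

With an unlimited supply of observations, each reference data set has law $\bar P^{\,nK}$. Some group runs out with probability at most

$$K\Big(\frac{eJn}{m-n}\Big)^{m-n}=K^{-\varepsilon+o(1)}.$$

A union bound over the J ≤ 1/α reference sets gives the claim.

**(b)** Let m = ⌊(1−ε)m*⌋, which is at least n for large K. Let A be the (m+1)-uniform hypergraph on K classes of K²m² vertices each, whose edges are the (m+1)-sets not contained in one class. A *clique* is a set all of whose (m+1)-subsets are edges. The cliques of A are exactly the sets that meet each class in at most m points.

The theorem of Hodkinson and Otto [13, Theorem 9], applied to A, gives a finite (m+1)-uniform hypergraph B, containing A as an induced subhypergraph, such that:

* every isomorphism between induced subhypergraphs of A extends to an automorphism of B;
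* every set of vertices of B, any two of which lie in a common edge, is mapped into A by an automorphism of B.

In particular, B has no clique of size mK+1.

The sample space is the vertex set of B. For each automorphism τ of B, include in $\mathcal A$ the alternative in which $P_k$ is uniform on the image of class k under τ.

*Permutation tests fail.* Take τ uniform and draw m observations per group. Ties have probability at most 1/K. Without ties the data are τ(v), where v is an ordered clique of A independent of τ. Every permutation of the entries of v is an isomorphism of that clique, so it extends to an automorphism of B. Hence τ(v) is exchangeable. The average power is at most α+1/K.

*A valid test succeeds.* With n observations per group, reject if the observations are distinct and form a clique. The power is at least 1−1/K.

For the level, draw 2mK i.i.d. points from any law. Call a set of indices *bad* if it is a tied pair, or an (m+1)-set whose values do not form an edge. Any mK+1 indices contain a bad set. Greedy removal therefore yields at least mK/(m+1) ≥ K/2 disjoint bad sets.

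Retain each index independently with probability n/(4m). Except with probability $e^{-nK/6}$, at most nK indices are retained. In that case pad them to nK indices without looking at the values. This gives an i.i.d. sample, on which the test can reject only if no bad set was retained in full. So the level is at most

$$e^{-nK/6}+\exp\Big(-\frac K2\Big(\frac n{4m}\Big)^{m+1}\Big)=e^{-nK/6}+\exp\big(-K^{\varepsilon+o(1)}\big)\longrightarrow0.\qquad∎$$

## 6. Proof of Theorem 1

Let T be the average of the given test function over $J=\lceil20(C_0+1)\rceil$ independent data sets, and let c = 1/2. For x ≤ 1/4 we have $4x(1-x)\le x^{1/5}$. So the Chernoff–Hoeffding bound gives

$$\Pr(T>c)\le(4\alpha(1-\alpha))^{J/2}\le\alpha^{2C_0+2}$$

under every null law. Likewise, $\Pr(T\le c)\le\beta^{2C_0+2}$ on $\mathcal A$.

For independence, apply Theorem 2(b). Since 4/α ≤ α⁻², the type II error is at most β²+α² ≤ β. The test uses 2Jn pairs.

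For K samples, regard T as a statistic of $n_k'=Jn_k+\lceil5\log(4K/\beta)\rceil$ observations from group k, ignoring the extra ones. Theorem 4 with η = 1 gives type II error at most β²+α²+β/2 ≤ β. The test uses $3n_k'$ observations from group k. ∎

## 7. Proofs of the propositions

**Proposition 6(a).** Let X, Y ∈ {±1} and Z ∈ [M]. The null consists of all laws under which X and Y are independent given Z. Under the alternatives, Z and X are independent and uniform, and Y = σ(Z)X for some σ: [M] → {±1}.

From the first two observations in each stratum that has at least two, compute

$$\xi=X_1X_2(Y_1Y_2-1)\in[-2,2].$$

Given the values of Z, these variables are independent. Under the null, Eξ = a²(b²−1) ≤ 0, where a and b are the stratum means of X and Y. Under the alternatives, Eξ = 1.

Reject if there are at least S such strata and the average of the ξ's exceeds 1/2. When n/√M → ∞, the number of such strata tends to infinity in probability under the alternatives. If S → ∞ slowly enough, Hoeffding's inequality shows that the test is consistent.

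Now take σ uniformly random and draw N observations. With probability at least 1−N³/M², no stratum has three observations. The strata are conditionally independent. In a stratum with two observations, $(X_1,X_2,Y_1,Y_2)$ is uniform subject to $X_1X_2Y_1Y_2=1$. This law is unchanged by swapping the X's or the Y's. So a within-stratum permutation test has average power at most α+N³/M². ∎

**Proposition 6(b).** Let X ∈ {0,1} and Y ∈ [M], with M even. Under the alternatives, Y is uniform and X = σ(Y) for a balanced σ. Put b = ⌈√M⌉+1 and n = 12b.

Reject if each value of X occurs at least 3b times and no value of Y occurs with both values of X. By Hoeffding's inequality, the type II error is at most $2e^{-n/8}$.

Under the null, condition on the X's. Any 2b i.i.d. points of [M] contain a tie with probability at least 1−e⁻², since the uniform law minimizes this probability. A random split into halves separates a given tied pair with probability at least 1/2. So two independent b-samples share a value with probability at least 0.4. The level is therefore at most 0.6³ < 1/4.

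For uniformly random σ, the data are G-invariant conditionally on the Y's being distinct. For N ≤ M/2, a level-1/4 permutation test thus has average type II error at least $\frac34e^{-N^2/M}$. Reaching $2e^{-n/8}$ requires $N=\Omega(\sqrt{Mn})=\Omega(n^{3/2})$. ∎

**Proposition 7.** Let Π be the law of the randomly permuted sample. It is known that

$$\int(d\Pi/d\mathbf Q)^2\,d\mathbf Q\le\prod_i(1-\rho_i)^{-1},$$

where the $\rho_i$ are nonnegative and sum to ρ.

* For independence, the $\rho_i$ are the squared nontrivial singular values of the kernel $dP/dP_\times$ ([2]; [15, Theorem 1]).
* For K samples, they are the nontrivial eigenvalues of the matrix $n_+^{-1}\int dP_{k(i)}dP_{k(j)}/d\bar P$, where k(i) is the group of observation i [12].

The product is at most 1/(1−ρ). By Cauchy–Schwarz, $\Pi(T>c)\le\sqrt{\mathbf Q(T>c)/(1-\rho)}$. If T > c and the test accepts, then the conditional permutation probability of {T > c} exceeds α. Markov's inequality gives the bound. ∎

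## References

1. M. Albert, B. Laurent, A. Marrel, A. Meynaoui. Adaptive test of independence based on HSIC measures. *Ann. Statist.* 50 (2022).
2. Z. Bai, T. Hsing. The broken sample problem. *Probab. Theory Related Fields* 131 (2005).
3. T. Berrett, I. Kontoyiannis, R. Samworth. Optimal rates for independence testing via U-statistic permutation tests. *Ann. Statist.* 49 (2021).
4. E. Candès, Y. Fan, L. Janson, J. Lv. Panning for gold: model-X knockoffs for high dimensional controlled variable selection. *J. R. Stat. Soc. B* 80 (2018).
5. E. Chung, J. Romano. Exact and asymptotically robust permutation tests. *Ann. Statist.* 41 (2013).
6. P. Delsarte. An algebraic approach to the association schemes of coding theory. *Philips Res. Rep. Suppl.* 10 (1973).
7. P. Diaconis. *Group Representations in Probability and Statistics.* IMS, 1988.
8. I. Diakonikolas, T. Gouleakis, D. Kane, J. Peebles, E. Price. Optimal testing of discrete distributions with high probability. *STOC* 2021.
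9. C. Domingo-Enrich, R. Dwivedi, L. Mackey. Cheap permutation testing. arXiv:2502.07672.
10. Y. Filmus. An orthogonal basis for functions over a slice of the Boolean hypercube. *Electron. J. Combin.* 23 (2016).
11. W. T. Gowers. Quasirandom groups. *Combin. Probab. Comput.* 17 (2008).
12. Y. Han, J. Niles-Weed. Approximate independence of permutation mixtures. arXiv:2408.09341.
13. I. Hodkinson, M. Otto. Finite conformal hypergraph covers and Gaifman cliques in finite structures. *Bull. Symbolic Logic* 9 (2003).
14. W. Hoeffding. The large-sample power of tests based on permutations of observations. *Ann. Math. Statist.* 23 (1952).
15. S. Jiao, Y. Wu, J. Xu. The broken sample problem revisited. arXiv:2503.14619.
16. I. Kim. Comparing a large number of multivariate distributions. *Bernoulli* 27 (2021); arXiv:1904.05741.
17. I. Kim, S. Balakrishnan, L. Wasserman. Minimax optimality of permutation tests. *Ann. Statist.* 50 (2022).
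18. I. Kim, M. Neykov, S. Balakrishnan, L. Wasserman. Local permutation tests for conditional independence. *Ann. Statist.* 50 (2022). See also arXiv:2308.05373.
19. E. Lehmann, C. Stein. On the theory of some non-parametric hypotheses. *Ann. Math. Statist.* 20 (1949).
20. S. Minsker. Geometric median and robust estimation in Banach spaces. *Bernoulli* 21 (2015).
21. A. Schrab, I. Kim, M. Albert, B. Laurent, B. Guedj, A. Gretton. MMD aggregated two-sample test. *J. Mach. Learn. Res.* 24 (2023).
22. M. Zou, J. Xu, P. Ding, F. Han. Decoupling and randomization for double-indexed permutation statistics. arXiv:2601.20018.
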